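# A Single Correlated Pair Makes Network Coding Capacity Inapproximable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many computable outer bounds are known for the capacity region of a noiseless network with correlated sources. This paper shows that no computable refinement of them converges to the capacity region. Fix any two finite-alphabet sources that are not conditionally independent given their common part. Their correlation may be arbitrarily weak. We add two independent uniform messages and prove the following for some fixed $\varepsilon>0$. Given an acyclic network carrying these four sources, no algorithm can distinguish edge capacities that suffice from capacities that remain insufficient after multiplication by $1+\varepsilon$. The source distribution is fixed, only the network varies, and the codes are unrestricted. The same holds for independent uniform sources if a single sink demands the bitwise AND of two of them. The main new tool is a rigidity theorem: an approximate isomorphism between two blocks of correlated pairs, specified only by entropies, acts as an orthogonal matrix on their maximal correlation functions. This allows a reduction from the undecidability theorem of Bowen, Chapman and Vidick for non-local games.

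## I. Introduction

For a single multicast session, the capacity of a network is given by its minimum cuts [1]. For several independent sessions, the capacity region can be expressed through entropy functions [2], and determining it is as hard as describing those functions [3]. Attention has therefore turned to outer bounds that can be evaluated. These include the linear programming (LP) bound [4], the progressive $d$-separating edge-set bound [5], and the functional dependence bound of Thakor, Grant and Chan [6].

The model of [6] allows correlated sources. In that setting, cuts determine the capacity region when every sink demands every source [7]. For general demands, tighter bounds have been obtained by describing the source distribution with auxiliary random variables [8], [9]. The question behind this work, left open in [6], is whether the capacity region has a computable characterization.

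Some exact questions are known to be undecidable. Examples are whether a network is solvable over some finite alphabet [10], [11], and whether a vector is almost entropic [12]. These results have no gap between the two answers. They are consistent with the existence of computable bounds that approach the capacity region to any desired accuracy.

In this paper we rule out such bounds. A single correlated pair is enough, and any pair will do unless it is conditionally independent given its common part. The case of independent sources whose sinks demand only messages remains open.

### A. Organization and Main Results

Section II gives the model and the known tools. The main result, Theorem 1, opens Section III. Section III-A proves the rigidity theorem, Theorem 2. Section III-B states an undecidable problem about permutations and matrices, which the Appendix derives from [13], a strengthening of $\mathsf{MIP}^*=\mathsf{RE}$ [14]. Sections III-C to III-E translate this problem into entropy conditions, then into functional dependencies, and finally into a network. Section IV compares the result with known bounds and hardness results.

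### B. Notation

Logarithms are natural. A single source symbol is written $\mathsf X$, and a block of i.i.d. symbols is written $X$. Hamming distance is $d_H$, the Euclidean norm is $|\cdot|$, and the Frobenius norm is $\|\cdot\|_F$. For an $N\times N$ matrix, $\|A\|_{hs}=\|A\|_F/\sqrt N$.

## II. Background

### A. Network Coding

We use the model of [6]. A network is a finite directed acyclic graph with edge capacities $\mathbf c=(c_e)$. Each source is available at some nodes and demanded at others. The tuple of sources is i.i.d. over time.

In a code of block length $n$, the message on an edge is a function of the messages entering its tail and the source blocks available there. Each sink estimates its demands in the same way.

**Definition 1 (Achievability).** The tuple $\mathbf c$ is *achievable* if there are codes of lengths $n=1,2,\dots$ whose block error probabilities tend to zero and whose edge alphabets satisfy $\limsup_n n^{-1}\log|\mathcal U_e^{(n)}|\le c_e$.

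### B. Common Information and Maximal Correlation

Let $(\mathsf X,\mathsf Y)$ have law $P$ on finite alphabets, with symbols of probability zero removed. Join $x$ to $y$ when $P(x,y)>0$. The *common part* $\mathsf K$ is the connected component of this graph that contains $(\mathsf X,\mathsf Y)$ [15]. It is a function of either source.

**Definition 2.** The pair is *non-extractable* if $I(\mathsf X;\mathsf Y\mid\mathsf K)>0$.

**Example 1.** Every dependent pair with full support is non-extractable. So is $(\mathsf A,\mathsf A\wedge\mathsf B)$ for independent fair bits $\mathsf A,\mathsf B$.

From now on $P$ is a fixed non-extractable law. Consider the channel
$$\Theta(x,x')=\sum_yP(y|x)P(x'|y).$$
As an operator on $L^2(P_{\mathsf X})$, it is self-adjoint with spectrum in $[0,1]$, and it acts separately on each component. Its fixed vectors are the functions of $\mathsf K$. If it had no eigenvalue in $(0,1)$, then $\mathsf X$ and $\mathsf Y$ would be independent given $\mathsf K$. Let $\mu$ be its largest eigenvalue in $(0,1)$. For constant $\mathsf K$, this is the squared maximal correlation [16].

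On each component $\kappa$, choose an orthonormal basis of the $\mu$-eigenspace in $L^2(P_{\mathsf X|\mathsf K=\kappa})$. Let $r(\kappa)\ge0$ be its size. For $x$ in $\kappa$, let $\varphi(x)\in\mathbb R^{r(\kappa)}$ list the values of the basis functions at $x$. Put $\bar r=\mathbb E\,r(\mathsf K)>0$.

**Definition 3 (Feature vector).** Let $(X,Y)\sim P^n$ have common part $K$. Its *feature vector* $\xi\in\mathbb R^N$ is the concatenation of the values of $\varphi$ on the $n$ symbols of $X$.

The dimension $N$ is a function of $K$ and has mean $\bar rn$. Given $K$, the vector $\xi$ has mean zero and identity covariance.

### C. Two Known Results

**Fact 1 (Marton [17]).** Let $V$ be a random word of length $n$ over a finite alphabet, and let $R$ be a random variable. For each $r$, let $Q_r$ be a product distribution. If $\mathbb E\,D(P_{V|R}\|Q_R)\le\delta n$, then there is a jointly distributed $V^*$, with conditional law $Q_R$ given $R$, such that $\mathbb E\,d_H(V,V^*)\le n\sqrt\delta$.

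We combine this with Fano's inequality. Over a fixed alphabet, $\mathbb E\,d_H(V,V^*)=o(n)$ implies $H(V|V^*)+H(V^*|V)=o(n)$.

**Fact 2 ([18], [19]).** Let $\zeta$ be a random vector with finitely many values. Let $G_i=\sqrt{\lambda_i}\,\zeta_i+\nu_i$, where $\lambda_i>0$ and $\nu$ is independent standard Gaussian noise. With $C=\operatorname{Cov}(\zeta\mid G)$,
$$\frac{\partial I(\zeta;G)}{\partial\lambda_i}=\tfrac12\,\mathbb E\,C_{ii},\qquad \frac{\partial^2I(\zeta;G)}{\partial\lambda_i\,\partial\lambda_j}=-\tfrac12\,\mathbb E\,C_{ij}^2.$$

## III. Main Results

**Theorem 1 (Inapproximability).** Let $(\mathsf X,\mathsf Y)$ be any non-extractable pair. There are $\varepsilon>0$ and finite uniform sources $\mathsf S,\mathsf T$, with $(\mathsf X,\mathsf Y)$, $\mathsf S$, $\mathsf T$ independent, for which the following holds. An algorithm maps each Turing machine to an acyclic network with sources $\mathsf X,\mathsf Y,\mathsf S,\mathsf T$ and rational capacities $\mathbf c$ such that:

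1. if the machine halts, then $\mathbf c$ is achievable;
2. if the machine does not halt, then $(1+\varepsilon)\mathbf c$ is not achievable.

The network forces a code to create several copies of the pair and isomorphisms between them that satisfy prescribed relations. Permutations satisfying the relations give such a code. Conversely, every code gives orthogonal matrices that nearly satisfy the relations. We begin with the tool for the converse.

### A. Rigidity of a Correlated Pair

**Definition 4 (Bridge).** Let $Z=(X,Y)$, $Z'=(X',Y')$ and $M$ take finitely many values. We call $M$ a *$\Delta$-bridge* between $Z$ and $Z'$ if each of the following is at most $\Delta$:
$$I(Z;M),\quad I(Z';M),\quad H(X|X',M),\quad H(X'|X,M),\quad H(Y|Y',M),\quad H(Y'|Y,M).$$

A bridge matches the walk $X\to Y\to X\to\cdots$ with the corresponding walk for $Z'$. The next lemma shows that many long walks amount to a Gaussian observation of the features.

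Let $\Gamma_t$ be the channel that, on input $x$, outputs the component of $x$ together with $\sqrt t\,\varphi(x)$ plus standard Gaussian noise. Let $\Lambda_{d,m}$ output $m$ independent samples from $\Theta^d(x,\cdot)$. Write $I(Q,\Lambda)$ for the mutual information across a channel $\Lambda$ with input law $Q$.

**Lemma 1.** If $d\to\infty$ and $m\mu^{2d}\to t>0$, then $\sup_Q|I(Q,\Lambda_{d,m})-I(Q,\Gamma_t)|\to0$.

*Proof.* Both channels reveal the component, so we may restrict to one component $\kappa$. There, the spectral expansion gives
$$\Theta^d(x,w)=P(w|\kappa)\bigl(1+\mu^du_d(x,w)\bigr),$$
where $u_d(x,w)\to\langle\varphi(x),\varphi(w)\rangle$ and $\sum_wP(w|\kappa)u_d(x,w)=0$.

Let the input be $x$ and the outputs be $w_1,\dots,w_m$. Up to a term common to all inputs, the log-likelihood of $x'$ is $\sum_j\log(1+\mu^du_d(x',w_j))$. Each summand is $O(\mu^d)$ and has mean
$$\mu^{2d}\bigl(\langle\varphi(x),\varphi(x')\rangle-\tfrac12|\varphi(x')|^2+o(1)\bigr).$$
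The summands for $x'$ and $x''$ have covariance $\mu^{2d}(\langle\varphi(x'),\varphi(x'')\rangle+o(1))$. By Lindeberg's theorem, the vector of log-likelihoods converges in law to that of $\Gamma_t$ under input $x$.

The entropy of the posterior is a bounded continuous function of this vector and of $Q$. Since $Q$ ranges over a compact set, its expectation converges uniformly in $Q$. ∎

**Theorem 2 (Rigidity).** For every $\eta>0$ there is $\delta>0$, depending only on $P$ and $\eta$, with the following property. Let $Z$ and $Z'$ each have law $P^n$, with common parts $K,K'$ and feature vectors $\xi\in\mathbb R^N$, $\xi'\in\mathbb R^{N'}$. Let $M$ be a $\delta n$-bridge between them. Then there are

- a random variable $G$, obtained from $(X,X')$ through a channel with independent noise, and
- an $N'\times N$ matrix $O$, determined by $(M,K,K',G)$, whose $\min(N,N')$ singular values all equal one,

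such that
$$H(K'|K,M)\le\eta n,\qquad I(G;X,X'\mid K,K')\le\eta n,\qquad \mathbb E|\xi'-O\xi|^2\le\eta n. \tag{1}$$

*Proof.* Take any sequence of instances with $\delta\to0$. It suffices to show that (1) eventually holds. We write $o(n)$ for a quantity whose ratio to $n$ tends to zero along this sequence. Put $R=(X,X',M)$.

*Step 1: matching the walks.* Fix $d$ and start from $(X_0,X_0')=(X,X')$. For $j=1,\dots,d$:

- draw $(Y_j,Y_j')$ from the law of $(Y,Y')$ given $(X,X',M)=(X_{j-1},X_{j-1}',M)$;
- draw $(X_j,X_j')$ from the law of $(X,X')$ given $(Y,Y',M)=(Y_j,Y_j',M)$.

Any two consecutive states, together with $M$, have the original joint law.

Let $V=(Y_1,X_1,\dots,Y_d,X_d)$, viewed as a word of length $n$. Let $Q_X$ be the product law of $n$ independent walks that start from the symbols of $X$ and alternate the channels $P(y|x)$ and $P(x|y)$. Then
$$\mathbb E[-\log Q_X(V)]=d\bigl(H(Y|X)+H(X|Y)\bigr).$$
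Conditioning each step on the entire past, including the primed variables, gives
$$H(V|R)\ge d\bigl(H(Y|X,X',M)+H(X|Y,Y',M)\bigr).$$
The bridge conditions give
$$H(Y|X,X',M)\ge H(Y|X)-I(Y;M|X)-H(X'|X,M)\ge H(Y|X)-2\delta n,$$
and likewise with $X$ and $Y$ exchanged. Hence $\mathbb E\,D(P_{V|R}\|Q_X)\le4d\delta n$.

By Fact 1 there is a word $W$ with $\mathbb E\,d_H(W,X_d)=o(n)$ whose law given $R$ is exactly that of $X$ passed symbolwise through $\Theta^d$. Construct $W'$ from the primed walk in the same way. Since $(X_d,X_d',M)$ has the law of $R$,
$$H(W|W',M)+H(W'|W,M)=o(n). \tag{2}$$

*Step 2: matching Gaussian observations.* For $t,s>0$, pass $X$ symbolwise through $\Gamma_t$ and $X'$ through $\Gamma_s$, using independent noise. Call the outputs $G_t$ and $G_s'$. They include $K$ and $K'$. Put
$$F(t,s)=I(X,X';G_t,G_s'\mid M),\qquad f(u)=I(P_{\mathsf X},\Gamma_u).$$
We claim that
$$F(t,s)=nf(t+s)+o(n). \tag{3}$$

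Fix $d$, and let $m=\lceil t\mu^{-2d}\rceil$ and $m'=\lceil s\mu^{-2d}\rceil$. Take $m+m'$ copies $(W_j,W_j')$ of $(W,W')$ that are independent given $R$. By (2) and $I(X;M)\le\delta n$,
$$\begin{aligned}
I\bigl(X,X';(W_j)_{j\le m},(W_j')_{j>m}\mid M\bigr)&=I\bigl(X;(W_j)_{j\le m+m'}\mid M\bigr)+o(n)\\
&=nI(P_{\mathsf X},\Lambda_{d,m+m'})+o(n).
\end{aligned}$$

On the left, each symbol of $X$ is observed through $\Lambda_{d,m}$ and each symbol of $X'$ through $\Lambda_{d,m'}$. Replace these $2n$ channels by $\Gamma_t$ and $\Gamma_s$, one at a time. In the chain rule, place the output being replaced last. Its contribution is then an average of $I(Q,\cdot)$, where $Q$ is the posterior of one input symbol given $M$ and all other outputs. By Lemma 1, each replacement changes the total by at most a number $\gamma_d$ that depends only on $P,t,s,d$ and tends to zero as $d\to\infty$.

Lemma 1 also gives $I(P_{\mathsf X},\Lambda_{d,m+m'})\to f(t+s)$. Taking the limit along the sequence and then letting $d\to\infty$ proves (3).

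Now $H(K,K'|M)\le F(t,t)$ and $f(2t)\le H(\mathsf K)+\bar rt$ for every $t>0$. Also $H(K|M)\ge nH(\mathsf K)-\delta n$. Therefore $H(K'|K,M)=o(n)$, which is the first bound in (1).

*Step 3: the conditional covariance.* Write
$$\operatorname{Cov}\bigl((\xi,\xi')\mid M,G_t,G_s'\bigr)=\begin{pmatrix}A&B^{\mathsf T}\\B&A'\end{pmatrix}.$$
Apply Fact 2 conditionally on $(M,K,K')$. This gives
$$\partial_tF=\tfrac12\mathbb E\operatorname{tr}A,\qquad \partial_t^2F=-\tfrac12\mathbb E\|A\|_F^2,\qquad \partial_s\partial_tF=-\tfrac12\mathbb E\|B\|_F^2,$$
with the analogous identities for $s$ and $A'$. It also gives $f'(u)\to\bar r/2$ and $f''(u)\to-\bar r/2$ as $u\to0$.

The function $F$ is concave in each variable. Thus (3) implies that $\partial_tF/n$ and $\partial_sF/n$ converge pointwise to $f'(t+s)$. Both lie in $[0,\bar r/2]$.

Choose $(t,s)$ uniformly from $[\theta,2\theta]^2$, independently of everything else, and include it in all expectations. The average of a second derivative over this square is an integral of first derivatives over its boundary. Hence the average of each second derivative of $F/n$ converges to the average of $f''(t+s)$.

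Write $a\doteq b$ if $\lim_{\theta\to0}\limsup|a-b|/n=0$, where the inner limit is along the sequence. We have shown that
$$\mathbb E\operatorname{tr}A\doteq\mathbb E\operatorname{tr}A'\doteq\mathbb E\|A\|_F^2\doteq\mathbb E\|A'\|_F^2\doteq\mathbb E\|B\|_F^2\doteq\bar rn. \tag{4}$$
Expanding the squares gives $\mathbb E\|A-I\|_F^2\doteq\mathbb E\|A'-I\|_F^2\doteq0$.

*Step 4: the matrix.* Take a singular value decomposition $B=\sum_j\sigma_ju_jv_j^{\mathsf T}$ with $\min(N,N')$ terms, and set $O=\sum_ju_jv_j^{\mathsf T}$. Testing the covariance matrix on $(v_j,-u_j)$ gives $\sigma_j\le1+\epsilon_j$, where
$$\epsilon_j=\tfrac12v_j^{\mathsf T}(A-I)v_j+\tfrac12u_j^{\mathsf T}(A'-I)u_j.$$
Since $\sum_j\epsilon_j^2\le\|A-I\|_F^2+\|A'-I\|_F^2$, we have $\mathbb E\sum_j\epsilon_j^2\doteq0$. From $\sigma_j\ge\sigma_j^2-\sigma_j\epsilon_j$ and Cauchy–Schwarz,
$$\mathbb E\sum_j\sigma_j\ge\mathbb E\|B\|_F^2-\Bigl(\mathbb E\|B\|_F^2\cdot\mathbb E\sum_j\epsilon_j^2\Bigr)^{1/2}\doteq\bar rn.$$

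Let $\bar\xi,\bar\xi'$ be the conditional means. By (4), $\mathbb E|\bar\xi|^2=\bar rn-\mathbb E\operatorname{tr}A\doteq0$, and similarly for $\bar\xi'$. Consequently
$$\mathbb E|\xi'-O\xi|^2\le\mathbb E\Bigl(\operatorname{tr}A+\operatorname{tr}A'-2\sum_j\sigma_j\Bigr)+2\mathbb E|\bar\xi|^2+2\mathbb E|\bar\xi'|^2,$$
so $\mathbb E|\xi'-O\xi|^2\doteq0$.

Finally, let $G=(t,s,G_t,G_s')$. The information across a Gaussian channel with unit noise is at most half the signal energy. Hence $I(G;X,X'|K,K')\le2\theta\bar rn$. A sufficiently small $\theta$ gives (1). ∎

**Remark 1.** Controlling a conditional covariance by a weak Gaussian observation is the idea of stochastic localization [20], [21]. Here it is combined with (3), which says that observations on the two sides of a bridge are interchangeable.

### B. Permutation Systems

**Definition 5.** A *permutation system* $\mathcal S$ consists of a finite set $\Sigma$ of symbols, two distinguished symbols $1,w\in\Sigma$, subsets $\Sigma_0,\Sigma_1\subseteq\Sigma$, and a set $\mathcal T\subseteq\Sigma^3$. The set $\mathcal T$ contains $(1,g,g)$ and $(g,1,g)$ for every $g$.

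A *solution* is a family of permutations $\pi_g$ of $\Omega\times\{0,1\}$, for a finite nonempty set $\Omega$, such that:

- $\pi_1$ is the identity and $\pi_w(\omega,b)=(\omega,1-b)$;
- $\pi_g\pi_{g'}=\pi_{g''}$ for $(g,g',g'')\in\mathcal T$;
- $\pi_g$ fixes $\Omega\times\{b\}$ pointwise for $g\in\Sigma_b$.

An *$\eta$-model* is a family of unitary matrices $U_g$ of a common size, with $U_1=I$, together with orthogonal projections $\Pi_0+\Pi_1=I$, such that:

- $\|U_w-I\|_{hs}\ge1/2$;
- $\|U_gU_{g'}-U_{g''}\|_{hs}\le\eta$ for $(g,g',g'')\in\mathcal T$;
- $\|(U_g-I)\Pi_b\|_{hs}\le\eta$ for $g\in\Sigma_b$.

**Lemma 2.** There are an absolute constant $\eta_0>0$ and an algorithm that maps Turing machines to permutation systems with the following property. If the machine halts, the system has a solution. Otherwise it has no $\eta_0$-model.

The proof is in the Appendix.

### C. From Entropies to Matrices

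We use six indices $a=ib$, with $i\in\{1,2,3\}$ and $b\in\{0,1\}$. For pairs $Z_a=(X_a,Y_a)$, write $X_i=(X_{i0},X_{i1})$, $Y_i=(Y_{i0},Y_{i1})$ and $Z_i=(X_i,Y_i)$.

**Definition 6 (Configuration).** A *$\delta$-configuration* of length $n$ for $\mathcal S$ consists of $Z=(X,Y)\sim P^n$ and jointly distributed variables $X_a,Y_a,L_a$ and $M^g_{ij}$, for $g\in\Sigma$ and $1\le i<j\le3$. Their alphabets are finite but otherwise arbitrary. They satisfy:

- **(C1)** $L_a$ is a $\delta n$-bridge between $Z$ and $Z_a$.
- **(C2)** $I(Z_a;(Z_{a'})_{a'\ne a})\le\delta n$.
- **(C3)** $M^g_{ij}$ is a $\delta n$-bridge between $Z_i$ and $Z_j$.
- **(C4)** $I(Z_1;M^{g'}_{12},M^g_{23},M^{g''}_{13})\le\delta n$ for $(g,g',g'')\in\mathcal T$.
- **(C5)** $I(Z_{1b};Z_{1,1-b},M^g_{12},M^1_{12})\le\delta n$ for $g\in\Sigma_b$.
- **(C6)** $I(Z_{10};Z_{11},Z_{21},M^1_{12})\le\delta n$ and $I(Z_{10};Z_{11},Z_{20},M^w_{12})\le\delta n$.

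Testing a product around a triangle, as in (C4), follows the Dowling geometries used in [11], [12].

**Lemma 3.** There are $\delta_0>0$ and $n_0$, depending only on $P$, such that every system with a $\delta_0$-configuration of length $n\ge n_0$ has an $\eta_0$-model.

*Proof.* Take a $\delta$-configuration. Call a quantity *negligible* if it is at most $\gamma n$, where $\gamma$ depends only on $P,\delta,n$ and tends to zero as $\delta\to0$ and $n\to\infty$. In particular, $\gamma$ does not depend on $\mathcal S$.

*Step 1: passing to true source blocks.* For each $a$, draw $(\tilde Z_a,\tilde L_a)$ from the law of $(Z,L_a)$ given $Z_a$, using independent randomness. This is the copy construction of [22]. Let $\tilde L=(\tilde L_a)_a$, and let $\mathbf V$ collect all the $Z_a$ and $M^g_{ij}$. Then
$$I(\tilde L;\mathbf V)\le\sum_aI(\tilde L_a;Z_a)\le6\delta n. \tag{5}$$

By (C1), (C2) and data processing, the entropies of the twelve variables $\tilde Z_a,\tilde L_a$ sum to at most their joint entropy plus $12\delta n$. Fact 1 therefore gives six exactly independent blocks $\hat Z_a\sim P^n$ at negligible expected Hamming distance from the $\tilde Z_a$. It follows that $I((\hat Z_a)_a;\tilde L)$ is negligible. By (C1), so are $H(\hat X_a|X_a,\tilde L)$ and $H(X_a|\hat X_a,\tilde L)$, and the same quantities for $Y$.

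Every mutual information in (C3)–(C6) has the form $I(Z_{\mathcal A};Z_{\mathcal B},\mathbf M)$, where $\mathcal A,\mathcal B$ are sets of indices and $\mathbf M$ is a tuple of bridges. Up to negligible terms,
$$I(\hat Z_{\mathcal A};\hat Z_{\mathcal B},\mathbf M,\tilde L)\le I(Z_{\mathcal A};Z_{\mathcal B},\mathbf M\mid\tilde L)\le I(Z_{\mathcal A};Z_{\mathcal B},\mathbf M)+I(\tilde L;\mathbf V).$$
Replace each $Z_a$ by $\hat Z_a$ and each $M^g_{ij}$ by $(M^g_{ij},\tilde L)$. By (5), conditions (C3)–(C6) still hold with negligible right-hand sides, and now $Z_i\sim P^{2n}$.

Let $K_i$ and $\xi_i=(\xi_{i0},\xi_{i1})\in\mathbb R^{N_i}$ be the common part and feature vector of $Z_i$. Apply Theorem 2 to each bridge, with independent noise. We obtain $G^g_{ij}$ and $O^g_{ij}$ for which the three quantities in (1) are negligible.

*Step 2: from vectors to matrices.* We first prove a general claim. Suppose that $R$ determines $K_{\mathcal A}$, a vector $v$, and a matrix $D$ of operator norm at most $2$. If $I(X_{\mathcal A};R|K_{\mathcal A})$ and $\mathbb E|D\xi_{\mathcal A}-v|^2$ are negligible, then so is $\mathbb E\|D\|_F^2$.

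To prove it, apply Fact 1 with $Q_R$ equal to the law of $X_{\mathcal A}$ given $K_{\mathcal A}$. Let $\xi^*$ be the feature vector of the resulting word. Since $\varphi$ is bounded, $\mathbb E|\xi^*-\xi_{\mathcal A}|^2$ is negligible. Given $R$, the vector $\xi^*$ has mean zero and identity covariance. Thus $\mathbb E\|D\|_F^2\le\mathbb E|D\xi^*-v|^2$, which is negligible.

Now take one of the conditions (C4)–(C6), with $Z_{\mathcal A}$ on the left of the semicolon. Let $R$ consist of the variables on the right, together with $K_i,K_j,G^g_{ij}$ for each bridge $M^g_{ij}$ among them. Then $I(X_{\mathcal A};R|K_{\mathcal A})$ is negligible by the chain rule:

- The condition itself bounds the contribution of the listed variables.
- Those variables and $K_{\mathcal A}$ determine $K_1$.
- The other common parts add a negligible amount, by the first bound in (1).
- Each $G^g_{ij}$ is independent of everything else given $(X_i,X_j)$. It therefore adds a negligible amount, by the second bound in (1).

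Let $\Pi_b$ and $\Pi_b'$ project onto the coordinates of $\xi_{1b}$ and $\xi_{2b}$. Write $D\approx D'$ if $\mathbb E\|D-D'\|_F^2$ is negligible. The claim and the third bound in (1) give
$$O^g_{23}O^{g'}_{12}\approx O^{g''}_{13}\quad\text{for }(g,g',g'')\in\mathcal T, \tag{6}$$
$$(O^g_{12}-O^1_{12})\Pi_b\approx0\quad\text{for }g\in\Sigma_b, \tag{7}$$
$$\Pi_1'O^1_{12}\Pi_0\approx0,\qquad \Pi_0'O^w_{12}\Pi_0\approx0. \tag{8}$$
For (6), take $v=0$. For (7), take $v=-(O^g_{12}-O^1_{12})\Pi_{1-b}\xi_1$. For (8), take $v=\Pi_1'(\xi_2-O^1_{12}\Pi_1\xi_1)$ and $v=\Pi_0'(\xi_2-O^w_{12}\Pi_1\xi_1)$. In each case $R$ determines $v$.

*Step 3: the model.* The dimension of each $\xi_{ib}$ is a sum of $n$ bounded i.i.d. terms, so it differs from $\bar rn$ by $O(\sqrt n)$ in expectation. Put $N=\max_iN_i$ and extend each $O^g_{ij}$ to an orthogonal matrix on $\mathbb R^N$. Assign the extra coordinates to $\Pi_1$ and $\Pi_1'$. These changes are negligible, so (6)–(8) persist.

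Write $O=O^1_{12}$ and $O'=O^1_{23}$, and define $U_g=O^{\mathsf T}O^g_{12}$. The triples $(1,g,g)$ and $(g,1,g)$ give
$$O^g_{13}\approx O'OU_g,\qquad O^g_{23}\approx O'OU_gO^{\mathsf T}.$$
Substituting into (6) gives $U_gU_{g'}\approx U_{g''}$ for every triple. Equation (7) gives $(U_g-I)\Pi_b\approx0$ for $g\in\Sigma_b$.

By (8), the matrices $O^1_{12}\Pi_0$ and $O^w_{12}\Pi_0$ are close to matrices with orthogonal ranges. Each has expected squared norm $\bar rn$. Hence $\mathbb E\|U_w-I\|_F^2\ge2\bar rn$ up to a negligible term, while $\mathbb EN=2\bar rn+O(\sqrt n)$.

Finally, take the direct sum of many independent samples of $((U_g)_g,\Pi_0,\Pi_1)$. By the law of large numbers, each squared norm in Definition 5 converges almost surely to the corresponding expected squared Frobenius norm divided by $\mathbb EN$. There are finitely many such norms. For small $\delta$ and large $n$, some finite direct sum is therefore an $\eta_0$-model. ∎

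### D. A System of Functional Dependencies

We next express Definition 6 using only functional dependencies and the entropies of single variables. Fix an integer $k$, and put $\ell=(\log k!)/k$ and $h=H(\mathsf X,\mathsf Y)$.

**Definition 7 (Dependence system).** The system $\mathcal F(\mathcal S,k)$ has a set of names $v$, each with a nominal rate $h_v$, and a list of dependencies $\mathcal D\to v$, where $\mathcal D$ is a set of names. It is built as follows.

1. Introduce names $X,X_a$ of rate $H(\mathsf X)$, names $Y,Y_a$ of rate $H(\mathsf Y)$, names $L_a$ of rate $\ell$, and names $M^g_{ij}$ of rate $2\ell$.
2. For each conditional entropy in (C1) and (C3), include a dependency from its conditioning variables to each of its other variables.
3. Write each mutual information in (C1)–(C6) as $I(\mathbf A;\mathbf B)$, where $\mathbf A$ is $Z$, $Z_a$ or $Z_i$. Introduce three new names $W,W',W''$ for it. Include $W\to v$ for each name $v$ in $\mathbf A$, $W'\to v$ for each name $v$ in $\mathbf B$, and $\{W,W'\}\to W''$.

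The rate of $W$ is $2h$ if $\mathbf A=Z_i$, and $h$ otherwise. The rate of $W'$ is given in the table, and the rate of $W''$ is the sum of the two. The last column is used in the proof of Lemma 4.

| Condition | Rate of $W'$ | Intended value of $W'$ |
|---|---|---|
| (C1) | $\ell$ | $L_a$ |
| (C2) | $5h$ | $(Z_{a'})_{a'\ne a}$ |
| (C3) | $2\ell$ | $M^g_{ij}$ |
| (C4) | $4\ell$ | $(M^{g'}_{12},M^g_{23})$ |
| (C5) | $3\ell$ | $(\tau_{1,1-b},\ \tau_{2,1-b},\ \tau_{2b}\tau_{1b}^{-1})$ |
| (C6), first | $3\ell$ | $(\tau_{11},\ \tau_{21},\ \tau_{20}\tau_{10}^{-1})$ |
| (C6), second | $3\ell$ | $(\tau_{11},\ \tau_{20},\ \tau_{21}\tau_{10}^{-1})$ |

A *$\delta$-realization* of length $n$ assigns finite-valued random variables $V_v$ to the names, with $(V_X,V_Y)\sim P^n$, such that
$$|H(V_v)-nh_v|\le\delta n,\qquad H(V_v\mid V_{\mathcal D})\le\delta n$$
for all names $v$ and all dependencies $\mathcal D\to v$.

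Every dependency has $|\mathcal D|\le3$. The nominal rates belong to a finite set that depends only on $P$ and $k$. Let $\mathsf S$ be uniform on $\operatorname{Sym}(k)^6$.

**Lemma 4.**

1. A $\delta$-realization of $\mathcal F(\mathcal S,k)$ contains a $16\delta$-configuration for $\mathcal S$.
2. Let $\delta>0$, and let $k$ be large enough in terms of $P$ and $\delta$. If $\mathcal S$ has a solution, then $\mathcal F(\mathcal S,k)$ has a $\delta$-realization by functions of the source blocks $(X,Y,S)$, with $V_X=X$ and $V_Y=Y$.

*Proof.* For part 1, each conditional entropy in (C1) and (C3) is at most $2\delta n$. For each mutual information,
$$I(W;W')\le H(W)+H(W')-H(W'')+H(W''|W,W')\le4\delta n.$$
The tuples $\mathbf A$ and $\mathbf B$ contain at most twelve names in total. Hence
$$I(\mathbf A;\mathbf B)\le I(W;W')+H(\mathbf A|W)+H(\mathbf B|W')\le16\delta n.$$

For part 2, take a solution on $\Omega\times\{0,1\}$ and put $n=k|\Omega|$. Here $o(\cdot)$ refers to $k\to\infty$, uniformly in the system and its solution.

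Let $\operatorname{Sym}(k)$ act on words of length $k$ by permuting positions. Fix a word $z$ of $k$ pairs whose empirical distribution is $P+o(1)$. Split $Z=(X,Y)$ into words $Z(\omega)$ of length $k$, indexed by $\Omega$. Choose $\sigma(\omega)\in\operatorname{Sym}(k)$, as a function of $Z(\omega)$, to minimize $d_H(\sigma(\omega)z,Z(\omega))$. By the law of large numbers, this distance has mean $o(k)$.

From $S$, read independent uniform permutations $\tau_a(\omega)$ for all six indices $a$ and all $\omega$. Write $\tau_i(\omega,b)=\tau_{ib}(\omega)$. For $\omega\in\Omega$ and $p\in\Omega\times\{0,1\}$, define
$$Z_a(\omega)=\tau_a(\omega)z,\qquad L_a(\omega)=\tau_a(\omega)\sigma(\omega)^{-1},\qquad M^g_{ij}(p)=\tau_j(\pi_gp)\,\tau_i(p)^{-1}.$$
Take $W=\mathbf A$, take $W'$ from the table, and take $W''=(W,W')$. Products in the table are taken separately for each $\omega$.

*Dependencies.* We have $Z_j(\pi_gp)=M^g_{ij}(p)Z_i(p)$. This identity holds for the two components separately, which gives the dependencies of (C3) exactly. The word $L_a(\omega)Z(\omega)$ has mean distance $o(k)$ from $Z_a(\omega)$, which gives those of (C1) up to $o(n)$.

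In each row of the table, $W'$ determines $\mathbf B$. For (C4), this follows from
$$M^{g''}_{13}(p)=M^g_{23}(\pi_{g'}p)\,M^{g'}_{12}(p).$$
For (C5), it holds because $\pi_g$ fixes $\Omega\times\{b\}$ pointwise and hence preserves its complement. The other rows follow directly from the definitions.

*Entropies.* Each of $X_a(\omega),Y_a(\omega),Z_a(\omega)$ is uniform on a type class. Thus $X_a,Y_a,Z_a$ have entropies $nH(\mathsf X),nH(\mathsf Y),nh$ up to $o(n)$. Each $L_a$, each $M^g_{ij}$, and each $W'$ outside row (C2) is a tuple of independent uniform permutations, and so has exactly its nominal entropy.

It remains to show that $I(W;W')=o(n)$, which gives the entropy of $W''$. In rows (C2)–(C6), the law of $W'$ is unchanged when we condition on the arrays $\tau_a$ that define $W$. So $W$ and $W'$ are independent. In row (C1), $L_a$ is independent of $Z$ because $\tau_a$ is uniform. Consequently
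$$I(Z_a;L_a)=H(Z_a)-H\bigl((\sigma(\omega)z)_\omega\bigr)=o(n),$$
since $(\sigma(\omega)z)_\omega$ has mean distance $o(n)$ from $Z$. ∎

### E. The Network

The following construction enforces dependencies by one-time pads, in the manner of [3]. Its losses do not grow with the number of dependencies.

Fix $\delta>0$ and put $h_0=H(\mathsf X,\mathsf Y,\mathsf S)$. Take $k$ large enough that every $h_v\le h_0$. Let $\mathsf T$ be uniform on $\mathbb Z_q$, where $\log q\ge h_0+3\delta$.

**Definition 8.** The network has the following *main edges*. Each has its own tail and head, and no edge enters its tail.

| Edge | Sources available at its tail | Nominal capacity |
|---|---|---|
| $e_v$, for each name $v$ | $\mathsf X,\mathsf Y,\mathsf S$ | $h_v$ |
| $\bar e_v$, for each name $v$ | $\mathsf X,\mathsf Y,\mathsf S$ | $h_0-h_v$ |
| $e_v^{\oplus}$, for each name $v$ | $\mathsf X,\mathsf Y,\mathsf S,\mathsf T$ | $\log q$ |
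| $e_{\mathcal D,v}$, for each dependency | $\mathsf X,\mathsf Y,\mathsf S$ | $0$ |

The actual capacity is a rational number that exceeds the nominal one by between $2\delta$ and $3\delta$. A sink *hears* a main edge if an edge of the same capacity joins the head of that edge to the sink. The sinks are of four types.

1. For each $v$, a sink hears $e_v,e_v^\oplus$ and demands $\mathsf T$.
2. For each $v$, a sink at which $\mathsf T$ is available hears $e_v^\oplus,\bar e_v$ and demands $\mathsf X,\mathsf Y,\mathsf S$.
3. For each $\mathcal D\to v$, a sink hears $e_u$ for $u\in\mathcal D$, $e_{\mathcal D,v}$ and $e_v^\oplus$, and demands $\mathsf T$.
4. One sink hears $e_X$ and demands $\mathsf X$. Another hears $e_Y$ and demands $\mathsf Y$.

**Lemma 5.** Put $\varepsilon=\delta/(\log q+3\delta)$. There is an absolute constant $C_0$ such that the following hold.

1. If there is a $\delta$-realization as in part 2 of Lemma 4, then $\mathbf c$ is achievable.
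2. If $(1+\varepsilon)\mathbf c$ is achievable, then there are $C_0\delta$-realizations of all sufficiently large lengths.

*Proof.* For part 1, apply the realization to many consecutive source blocks and code over these i.i.d. repetitions.

- On $e_v$, send a fixed-length source code for $V_v$.
- On $e_v^\oplus$, send that codeword, written as a word over $\mathbb Z_q$, plus $T$.
- On $\bar e_v$, send a Slepian–Wolf code [23] for $(X,Y,S)$ given $V_v$.
- On $e_{\mathcal D,v}$, send a Slepian–Wolf code for $V_v$ given $V_{\mathcal D}$.

Each capacity strictly exceeds the rate required. A sink of type 1 subtracts the codeword. A sink of type 2 subtracts $T$, recovers $V_v$, and then recovers $(X,Y,S)$. A sink of type 3 recovers $V_{\mathcal D}$ and then $V_v$, recomputes the codeword, and subtracts it. Sinks of type 4 decode directly. All error probabilities tend to zero. A bounded number of leftover source symbols can be sent uncoded, so every block length is covered.

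For part 2, take a code of large length $n$. Let $E_v,\bar E_v,E_v^\oplus,E_{\mathcal D,v}$ be the messages on the main edges. Each has entropy at most $n$ times its nominal capacity plus $5\delta n$. By Fano's inequality, the demand of each sink has entropy at most $\delta n$ given the main edges it hears and the sources available to it. All constants in $O(\cdot)$ below are absolute.

Since $T$ is independent of $E_v$, the sink of type 1 gives
$$H(E_v^\oplus|E_v,T)\le H(E_v^\oplus)-H(T)+H(T|E_v^\oplus,E_v)=O(\delta n). \tag{9}$$
The same argument at a sink of type 3, with $E_{\mathcal D}=(E_u)_{u\in\mathcal D}$, gives
$$H(E_v^\oplus\mid E_{\mathcal D},E_{\mathcal D,v},T)=O(\delta n). \tag{10}$$
The sink of type 2 gives $nh_0\le H(E_v^\oplus|T)+H(\bar E_v)+\delta n$. Hence
$$H(E_v^\oplus|T)\ge nh_v-O(\delta n). \tag{11}$$

Now use the identity
$$H(E_v)+H(E_v^\oplus|E_v,T)=H(E_v^\oplus|T)+H(E_v|E_v^\oplus,T).$$
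Together with (9), (11) and $H(E_v)\le n(h_v+5\delta)$, it yields
$$|H(E_v)-nh_v|=O(\delta n),\qquad H(E_v|E_v^\oplus,T)=O(\delta n).$$
Since $T$ is independent of $(E_v,E_{\mathcal D})$, equation (10) then gives
$$H(E_v|E_{\mathcal D})\le H(E_{\mathcal D,v})+H(E_v^\oplus|E_{\mathcal D},E_{\mathcal D,v},T)+H(E_v|E_v^\oplus,T)=O(\delta n).$$

Finally, the sinks of type 4 give $H(X|E_X)\le\delta n$, and therefore $H(E_X|X)=O(\delta n)$. The same holds for $Y$. Taking $V_X=X$, $V_Y=Y$, and $V_v=E_v$ for all other names gives the realization. ∎

*Proof of Theorem 1.* Take $\delta_0$ from Lemma 3 and put $\delta=\delta_0/(16C_0)$. Choose $k$ large enough for Lemma 4 and Definition 8, and then choose $q$ and $\varepsilon$ as above. These choices depend only on $P$. Only finitely many nominal capacities can occur, so their rational replacements can be built into the algorithm. No computability assumption on $P$ is needed.

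Given a machine, the algorithm computes the system $\mathcal S$ of Lemma 2, then $\mathcal F(\mathcal S,k)$, and then the network of Definition 8.

If the machine halts, $\mathcal S$ has a solution. By Lemmas 4 and 5, $\mathbf c$ is achievable.

Conversely, suppose that $(1+\varepsilon)\mathbf c$ is achievable. Lemmas 5 and 4 give $\delta_0$-configurations of arbitrarily large length. Lemma 3 gives an $\eta_0$-model, and so by Lemma 2 the machine halts. ∎

**Remark 2.** Each source can be placed at a single node, joined by sufficiently large edges to the nodes where it was available. The converse does not use the capacities of those edges.

**Corollary 1.** For the sources of Theorem 1, let $\lambda^*=\inf\{\lambda>0:\lambda\mathbf c\text{ is achievable}\}$. No algorithm computes, for every network with $0<\lambda^*<\infty$, a rational $\lambda$ with $\lambda\le\lambda^*<(1+\varepsilon)\lambda$.

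*Proof.* The networks of Definition 8 have $0<\lambda^*<\infty$. On them, such an algorithm would output $\lambda\le1$ exactly when the machine halts. ∎

**Corollary 2 (Independent sources and one AND).** The conclusion of Theorem 1 holds for four fixed independent uniform sources $\mathsf A,\mathsf B,\mathsf S,\mathsf T$, where $\mathsf A,\mathsf B$ are bits, one sink demands $\mathsf A\wedge\mathsf B$, and every other sink demands a set of sources.

*Proof.* Take $(\mathsf X,\mathsf Y)=(\mathsf A,\mathsf A\wedge\mathsf B)$. In Definition 8, replace $\mathsf X,\mathsf Y$ by $\mathsf A,\mathsf B$ at the tails of the main edges and in the demands of type 2. Put $h_0=H(\mathsf A,\mathsf B,\mathsf S)$. The proof of Lemma 5 is otherwise unchanged, and only the second sink of type 4 demands a function. ∎

## IV. Comparison

### A. Graphical and Geometric Bounds

**Definition 9.** An *effective outer bound* is an algorithm that takes a network with rational capacities $\mathbf c$ and halts only if $\mathbf c$ is not achievable. If it halts, it *excludes* $\mathbf c$.

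When $P$ has rational probabilities, the cut-set bound, the functional dependence bound [6] and the LP bound [4] are effective. The LP bound remains effective after adding any recursively enumerable family of valid information inequalities, or of auxiliary variables with rational conditional laws in the manner of [9]. A search for a converse proof in a sound, recursively axiomatized theory is also an effective outer bound.

**Corollary 3.** Fix the sources and the constant $\varepsilon$ of Theorem 1. For every effective outer bound there is a network on which it fails to exclude $\mathbf c$, although $(1+\varepsilon)\mathbf c$ is not achievable.

*Proof.* Otherwise the bound would halt on the network of a machine exactly when that machine does not halt. The set of non-halting machines would then be recursively enumerable, which is false. ∎

It was known that the LP bound is loose, and that finitely many additional linear information inequalities cannot make it tight [3]. For correlated sources, Corollary 3 applies to all effective bounds, including infinite hierarchies, with one value of $\varepsilon$.

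### B. Undecidability and Hardness Results

The closest earlier results are those of Li [10], Kühne and Yashfe [11], and Yashfe [12]. They do not need correlated sources, and in that respect Theorem 1 does not subsume them. However, they concern exact solvability or exact membership, and do not exclude approximation to any prescribed accuracy.

Langberg and Sprintson [24] prove hardness of approximation for restricted classes of codes under a complexity assumption. Theorem 1 is unconditional. It allows nonlinear codes of every block length and places no limit on the running time of the algorithm.

## V. Conclusion

The capacity region of noiseless networks with correlated sources cannot be approximated by an algorithm. This remains true when the source distribution is fixed and its only dependence is one arbitrarily weak non-extractable pair. Every effective outer bound must therefore lose a fixed factor on some network.

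Two questions remain. The constant $\varepsilon$ depends on the pair, and we have not estimated it. More importantly, we do not know whether the capacity region can be approximated when the sources are independent and all sinks demand messages. By Corollary 2, an algorithm for that case could not be extended to allow even one sink that demands an AND.

## Appendix: Proof of Lemma 2

A *game* consists of a finite set of questions, a distribution on pairs $e=(x,y)$ of questions, and a set $\mathrm{Acc}_e$ of accepted answer pairs for each $e$. Answers to a question $x$ are binary vectors of a prescribed length. We consider only pairs $e$ of positive probability and questions that occur in them.

A *strategy* assigns to each $x$ orthogonal projections $(P^x_a)_a$ that sum to the identity on a common space $\mathbb C^N$. On $e=(x,y)$, it answers $(a,b)$ with probability $N^{-1}\operatorname{tr}(P^x_aP^y_b)=\|P^x_aP^y_b\|_{hs}^2$. Its *observables* are the matrices $\sum_a(-1)^{a_i}P^x_a$.

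In a *tailored* game, some answer bits are marked readable. For each $e$ and each value of the readable bits of $(a,b)$, the accepted pairs form an affine subspace over $\mathbb F_2$ or the empty set. We call the nonempty ones the *cells* of $e$.

**Fact 3 (Bowen, Chapman and Vidick [13, Theorem 1.1]).** An algorithm maps each Turing machine to a tailored game with the following properties. If the machine does not halt, every strategy wins with probability at most $1/2$. If it halts, some strategy wins with probability one and satisfies three conditions:

- all its observables are signed permutation matrices;
- the observables of readable bits are diagonal;
- $P^x_a$ and $P^y_b$ commute for every $e=(x,y)$ and all $a,b$.

**Fact 4 (Gowers and Hatami [25]).** Let $V$ map a finite group to the $N\times N$ unitary matrices, with $\|V_gV_{g'}-V_{gg'}\|_{hs}\le\eta$ for all $g,g'$. If $\eta$ is below an absolute constant, there is a unitary representation $\rho$ of dimension between $N$ and $(1+O(\eta^2))N$ such that $\|\rho(g)-V_g\oplus I\|_{hs}=O(\eta)$ for all $g$. The implied constants are absolute.

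Tailored games were turned into tests on permutations in [26]. The version below is designed to be sound against unitary matrices, with an absolute constant.

*Construction.* Let $\mathcal G_e$ be the additive group of functions $\lambda:\mathrm{Acc}_e\to\mathbb F_2$ that are affine on each cell. It contains the constant $\mathbf 1$ and the linear functions $\langle\alpha,a\rangle$ and $\langle\beta,b\rangle$. Call $\lambda,\lambda'$ *separated* if on every cell at least one of them vanishes identically.

Take symbols $1,w,J$, symbols $[x,\alpha]$ for all linear functionals $\alpha$ on the answers to $x$, and symbols $[e,\lambda]\in\Sigma_1$ for $\lambda\in\mathcal G_e$. Impose the following relations.

- **(R1)** $[x,\alpha][x,\alpha']=[x,\alpha+\alpha']$ and $[e,\lambda][e,\lambda']=[e,\lambda+\lambda']$.
- **(R2)** For $e=(x,y)$: $[e,\mathbf 1]=J$, $[e,\langle\alpha,a\rangle]=[x,\alpha]$ and $[e,\langle\beta,b\rangle]=[y,\beta]$.
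- **(R3)** For each separated pair, with new symbols $c$ and $c'\in\Sigma_0$: $c[e,\lambda]=[e,\lambda]c$ and $c[e,\lambda']=c'c$.
- **(R4)** $ww=1$ and, with a new symbol $c_0$, $c_0JwJw=wc_0$.

Convert these relations to triples by adding a symbol for each prefix of each word, and add the triples required by Definition 5. All words have length at most five. Thus every relation holds up to $O(\eta)$ in an $\eta$-model.

*If the machine halts.* Take the strategy of Fact 3. The products $P^x_aP^y_b$ are mutually orthogonal projections, and they vanish for rejected pairs. Hence
$$u_e(\lambda)=\sum_{(a,b)\in\mathrm{Acc}_e}(-1)^{\lambda(a,b)}P^x_aP^y_b$$
is a representation of $\mathcal G_e$ with $u_e(\mathbf 1)=-I$.

The sum of $P^x_aP^y_b$ over a cell is a joint spectral projection of the readable observables, so it is diagonal. On its range, $u_e(\lambda)$ is a product of observables up to sign. Therefore $u_e(\lambda)$ is a signed permutation matrix, and it permutes the set $\Omega$ of signed standard basis vectors.

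Let $[e,\lambda]$ act by this permutation on $\Omega\times\{0\}$ and trivially on $\Omega\times\{1\}$. Define $[x,\alpha]$ and $J$ in the same way from $\sum_a(-1)^{\langle\alpha,a\rangle}P^x_a$ and $-I$. Then (R1) and (R2) hold.

If $\lambda,\lambda'$ are separated, then $u_e(\lambda)$ and $u_e(\lambda')$ move disjoint subsets of $\Omega$. Let $c$ exchange $(\omega,0)$ and $(\omega,1)$ for every $\omega$ moved by $u_e(\lambda')$. Let $c'$ act by $u_e(\lambda')$ on $\Omega\times\{1\}$ only. This gives (R3).

Both $JwJw$ and $w$ act as involutions without fixed points, so they are conjugate. This gives (R4), and the system has a solution.

*If there is an $\eta$-model.* Write $\approx$ for equality up to $O(\eta)$ in $\|\cdot\|_{hs}$, and assume that $\eta$ is small.

For a separated pair, $I-U_{[e,\lambda]}\approx(I-U_{[e,\lambda]})\Pi_0$. Also $(I-U_{c'})\Pi_0\approx0$, which by unitarity implies $\Pi_0(I-U_{c'})\approx0$. Thus $(I-U_{[e,\lambda]})(I-U_{c'})\approx0$. Conjugating by $U_c$ and using (R3) gives
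$$(I-U_{[e,\lambda]})(I-U_{[e,\lambda']})\approx0. \tag{12}$$

By (R1) and (R2), $U_J^2\approx I$. Hence $U_J\approx I-2\Pi$, where $\Pi$ is the spectral projection of $U_J$ for eigenvalues with negative real part. By (R4),
$$\tfrac12\le\|U_w-I\|_{hs}\le2\|U_J-I\|_{hs}+O(\eta).$$
So the range of $\Pi$ has at least $1/100$ of the dimension.

Each $U_{[e,\lambda]}$ and $U_{[x,\alpha]}$ commutes with $\Pi$ up to $O(\eta)$. Compress these matrices to the range of $\Pi$ and replace each by the unitary factor of its polar decomposition. Relations (R1), (R2) and (12) still hold up to $O(\eta)$, now with $J$ represented by $-I$.

Apply Fact 4 to each group in (R1), and add trivial summands to reach a common dimension. We obtain representations $\rho_e,\rho_x$ on one space that satisfy (12) and
$$\rho_e(\mathbf 1)\approx-I,\qquad \rho_e(\langle\alpha,a\rangle)\approx\rho_x(\alpha),\qquad \rho_e(\langle\beta,b\rangle)\approx\rho_y(\beta). \tag{13}$$
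The decomposition $\rho_x(\alpha)=\sum_a(-1)^{\langle\alpha,a\rangle}P^x_a$ defines a strategy. We bound its losing probability on a fixed pair $e=(x,y)$.

Write $\rho_e(\lambda)=\sum_\chi(-1)^{\chi(\lambda)}E_\chi$, where $\chi$ ranges over the linear functionals on $\mathcal G_e$. Give $\chi$ the weight $\|E_\chi\|_{hs}^2$. The group $\mathcal G_e$ is a direct sum with one summand for each cell. There are three cases.

- The functionals with $\chi(\mathbf 1)=0$ have total weight $O(\eta^2)$, by (13).
- Suppose that $\chi$ is nonzero on two summands. Choose a uniformly random set of cells. Choose $\lambda$ uniformly among the functions supported on it, and $\lambda'$ uniformly among those supported on its complement. Then $\chi(\lambda)=\chi(\lambda')=1$ with probability at least $1/8$. Averaging the squared norm in (12) shows that these functionals have total weight $O(\eta^2)$.
- Every remaining $\chi$ is a functional on the affine functions of one cell, with $\chi(\mathbf 1)=1$. Such a functional is evaluation at a point of that cell, which is an accepted pair.

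Define $a(\chi)$ by $\chi(\langle\alpha,a\rangle)=\langle\alpha,a(\chi)\rangle$ for all $\alpha$, and define $b(\chi)$ similarly. Put $Q_a=\sum_{a(\chi)=a}E_\chi$ and $Q_b'=\sum_{b(\chi)=b}E_\chi$. The three cases show that
$$\sum_{(a,b)\notin\mathrm{Acc}_e}\|Q_aQ_b'\|_{hs}^2=O(\eta^2).$$
By (13) and Parseval's identity, $\sum_a\|P^x_a-Q_a\|_{hs}^2$ and $\sum_b\|P^y_b-Q_b'\|_{hs}^2$ are $O(\eta^2)$. Finally,
$$P^x_aP^y_b=Q_aQ_b'+(P^x_a-Q_a)P^y_b+Q_a(P^y_b-Q_b').$$
Summing squared norms over the rejected pairs shows that the strategy loses on $e$ with probability $O(\eta^2)$.

All the constants are absolute. For a sufficiently small absolute $\eta_0$, an $\eta_0$-model therefore gives a strategy that wins with probability greater than $1/2$. By Fact 3, the machine halts. ∎
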